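\documentclass{amsart}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Absolutely simple jacobians over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Howe and Zhu \cite{HZ} showed that over every field there are absolutely simple abelian varieties of every dimension, and they asked whether the same is true of jacobians. The answer is yes for infinite fields; as far as we know, it has not been known for any finite field. We prove that the answer is yes for all fields, with at most finitely many exceptions. We also prove that over \emph{every} finite field absolutely simple jacobians occur in a set of dimensions of positive lower density.

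The results are stated in \S\ref{main}. In \S\ref{four} we express the action of Frobenius modulo $4$ on a hyperelliptic jacobian through symbols attached to pairs of branch points. In \S\ref{poly} we show that the jacobian is absolutely simple once its characteristic polynomial is $2$-adically close to a certain model. In \S\ref{curves} we choose branch points that force this closeness, starting from a suitable expression of the genus as a sum of powers of $2$. Such expressions are found in \S\ref{sums}, where the proofs are completed.

Everywhere $k=\F_q$ is a finite field, $k_a$ is its algebraic closure and $\sigma$ is the automorphism $x\mapsto x^q$ of $k_a$. We put $\nu=2$ if $q$ is odd and $\nu=1$ if $q$ is even. The number $1$ counts as a power of $2$.

\section{Jacobians of prescribed dimension}\label{main}

Let $g\ge2$. Call the pair $(q,g)$ \emph{realizable} if there is a hyperelliptic curve of genus $g$ over $\F_q$ whose jacobian $J$ has the following property: the algebra $\End^0(J)$ of its $k_a$-endomorphisms is a field of degree $2g$. Such a $J$ is absolutely simple, and by \cite{Tate} its Weil polynomial is irreducible.

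\begin{thm}\label{all}
There are absolute constants $g_0$ and $q_0$ such that:
\begin{itemize}
\item[(i)] $(q,g)$ is realizable for all $q\ge 2^{190}$ and all $g\ge g_0$;
\item[(ii)] $(q,g)$ is realizable for all $q\ge q_0$ and all $g\ge2$.
\end{itemize}
\end{thm}

\begin{thm}\label{dense}
Put $r_2=r_3=4$, $r_5=2$, and $r_q=1$ for all other prime powers $q$. For every $q$, the number of multiples $g\le X$ of $r_q$ for which $(q,g)$ is not realizable is $O(X^{1-c})$. Here $c>0$ and the implied constant are absolute.
\end{thm}

\begin{cor}
Over every field $K$ with at least $q_0$ elements there is an absolutely simple jacobian of every positive dimension.
\end{cor}

\begin{proof}
Dimension $1$ is trivial. If $K$ is algebraic over $\F_p$, it contains a finite field with at least $q_0$ elements, and Theorem \ref{all} applies. For the other fields the assertion is known, as explained in \cite[\S1]{HZ}. It is due to Mori \cite{Mori} and Zarhin \cite{Zarhin} in characteristic $0$, and follows from Katz--Sarnak \cite[\S\S10.1--10.2]{KS} in characteristic $p$.
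\end{proof}

\begin{rem}
For the finitely many fields with fewer than $q_0$ elements we do not obtain every dimension, so for them the question of Howe and Zhu remains open. Our constants are effective but very large.
\end{rem}

\begin{rem}
Howe and Zhu settled dimensions $2$ and $3$ over all finite fields. Monodromy methods give absolutely simple jacobians of a \emph{fixed} dimension over finite fields that are large in terms of that dimension; see Chavdarov \cite{Chav}, Chai--Oort \cite{CO}, Kowalski \cite{Kow} and Achter--Pries \cite{AP}. The point of Theorem \ref{all} is that the bound on $q$ does not depend on $g$.

For fixed $q$, Aubry and Blache \cite{AB} obtained, conditionally, infinitely many hyperelliptic curves with irreducible Weil polynomial. Reduction modulo $2$ (see \cite{Costa}) gives irreducible Weil polynomials for odd $q$ when $2g+1$ is a prime with primitive root $2$. The infinitude of such primes has been announced in \cite{Artin}, but the corresponding $g$ have density zero.
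\end{rem}

\section{Frobenius modulo $4$}\label{four}

Let $B\subset k_a$ be a $\sigma$-stable set of $\nu g+1$ elements containing $0$, and put $S=B\setminus\{0\}$. If $q$ is even, choose also $a_\beta\in k_a^*$ for $\beta\in B$, with $a_{\sigma\beta}=\sigma a_\beta$, and put $\varphi_\beta=a_\beta/(x+\beta)$. Consider the hyperelliptic curve $C$ of genus $g$ over $k$ given by
$$y^2=\prod_{\beta\in B}(x-\beta)\quad(q\text{ odd}),\qquad y^2+y=\sum_{\beta\in B}\varphi_\beta\quad(q\text{ even}).$$
Let $J$ be its jacobian. For odd $q$ let $\Lambda$ be the Tate module $T_2(J)$. For even $q$ put $\Lambda=H^1_{\text{\'et}}(C_{k_a},\Z_2)=\Hom(T_2(J),\Z_2)$.

Fix a finite extension $F$ of $k$ containing $B$. For distinct $\alpha,\beta\in B$ define a \emph{symbol} $[\alpha,\beta]\in\F_2$ as follows. If $q$ is odd, it is $0$ exactly when $\alpha-\beta$ is a square in $F$. If $q$ is even, it is $\Tr_{F/\F_2}\varphi_\alpha(\beta)$. In both cases put
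$$[\alpha,\alpha]=\sum_{\beta\in B,\ \beta\ne\alpha}[\beta,\alpha].$$
We always have $[\sigma\alpha,\sigma\beta]=[\alpha,\beta]$.

\begin{lem}\label{redei}
The $\Z_2$-module $\Lambda$ is free of rank $\nu g$; in particular, $J$ is ordinary if $q$ is even. The space $\Lambda/2\Lambda$ has a basis $(\eps_\alpha)_{\alpha\in S}$ with $\sigma\eps_\alpha=\eps_{\sigma\alpha}$. If we write $\sigma^{[F:k]}=1+2N$ on $\Lambda$, then
$$N\eps_\alpha=\sum_{\beta\in S}([\alpha,\beta]+[\alpha,0])\,\eps_\beta .$$
\end{lem}

\begin{rem}
This is a form of R\'edei's matrix \cite{Redei}; see \cite{BHJ} for function fields, including Artin--Schreier extensions, and \cite{Yelton} for the Galois action on $J[4]$.
\end{rem}

\begin{proof}[Proof of Lemma \ref{redei}]
Let $q$ be odd. For $\beta\in B$ let $\eps_\beta\in J[2]$ be the class of $(\beta,0)-\infty$. These classes span $J[2]$, the only relation is $\sum\eps_\beta=0$, and the Weil pairing $\omega$, written additively, satisfies $\omega(\eps_\alpha,\eps_\beta)=1$ for $\alpha\ne\beta$. The point $N\eps_\alpha$ is the value at the Frobenius of $F$ of the Kummer cocycle of $\eps_\alpha$. By \cite{Schaefer}, pairing the Kummer cocycle of $(x_0,y_0)-\infty$ with $\eps_\beta$ gives the quadratic character attached to $x_0-\beta$, provided that $x_0\ne\beta$. Hence
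\begin{equation}\label{pair}
\omega(N\eps_\alpha,\eps_\beta)=[\alpha,\beta]
\end{equation}
for $\alpha\ne\beta$. Summing over the $2g$ points $\beta\neq\alpha$ gives \eqref{pair} for $\alpha=\beta$. It remains to note that the $\eps_\beta$-coordinate of $x\in J[2]$ is $\omega(x,\eps_\beta+\eps_0)$.

Let $q$ be even, and put $f=\sum\varphi_\beta$ and $\wp(z)=z^2+z$. Since $f+\varphi_\beta$ is regular at $\beta$, the equation $\wp(z)=\varphi_\beta$ defines an \'etale double cover of $C_{k_a}$. Let $\eps_\beta$ be its class. The $\varphi_\beta$ are independent modulo $\wp(k_a(x))$, so by Artin--Schreier theory the only relation is $\sum\eps_\beta=0$. The $2$-rank of $J$ is at most $g$, so we get the asserted basis.

Fix $\alpha\in S$ and put $\psi=f+\varphi_\alpha$. Choose $c_\beta\in k_a$ with $\wp(c_\beta)=\varphi_\alpha(\beta)$ for $\beta\ne\alpha$ and $\wp(c_\alpha)=\psi(\alpha)^2$. Consider the cover of $C_{k_a}$ given by
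\begin{equation}\label{cover}
\wp(z_1)=\varphi_\alpha,\qquad \wp(z_3)=z_1\psi+\sum_{\beta\in B}c_\beta\varphi_\beta .
\end{equation}
Put $z_2=y+z_1$, so that $\wp(z_2)=\psi$. The cover is cyclic of degree $4$, with generator $(z_1,z_3)\mapsto(z_1+1,z_3+z_2)$.

It is \'etale away from $B$. Above $\beta\ne\alpha$ the function $z_1$ is a power series in $x+\beta$ with constant term $c_\beta$ or $c_\beta+1$. So the right side of the second equation differs from $0$ or from $f=\wp(y)$ by a regular function, and the cover is \'etale there. Above $\alpha$ the same argument applies, because $z_1\psi=z_2^2\varphi_\alpha+\wp(z_1z_2)$. Thus \eqref{cover} defines a lift of $\eps_\alpha$ to $\Lambda/4\Lambda$. The Frobenius of $F$ replaces each $c_\beta$ by $c_\beta+[\alpha,\beta]$, and so it adds $2\sum_{\beta\in B}[\alpha,\beta]\eps_\beta$ to this lift. Now substitute $\eps_0=\sum_{\beta\in S}\eps_\beta$.
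\end{proof}

\begin{lem}\label{crit}
Suppose that $\sigma$ has eigenvalues $\lambda_1,\dots,\lambda_g$ on $\Lambda$ that are conjugate over $\Q_2$. Form the list of $\nu g$ numbers consisting of the $\lambda_i$ and, if $q$ is odd, the $q/\lambda_i$. Suppose that no ratio of two entries in different positions is a root of unity. Then $\End^0(J)$ is a field of degree $2g$.
\end{lem}

\begin{proof}
The list consists of all the eigenvalues of $\sigma$. Let $A\ne0$ be an abelian subvariety of $J$, defined over $\F_{q^n}$; it is ordinary if $q$ is even. It gives a $\sigma^n$-stable subspace or quotient of $\Lambda\otimes\Q$ of dimension $\nu\dim A$. The set of eigenvalues of $\sigma^n$ on this space is stable under conjugation over $\Q_2$ and, for odd $q$, under $x\mapsto q^n/x$. So it contains the $n$th powers of all the entries of the list. These are distinct, whence $A=J$. The Weil polynomial of $J$ over each $\F_{q^n}$ has simple roots, so $\End^0(J)$ is commutative of dimension $2g$ by \cite[Theorem 2]{Tate}. Since $J$ is absolutely simple, it is a field.
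\end{proof}

\begin{lem}\label{weil}
Let $b_1,\dots,b_n$ be distinct elements of $\F_Q$, where $n\ge1$. If $Q$ is odd, prescribe the quadratic characters of the $\gamma-b_i$. If $Q$ is even, prescribe the absolute traces of $\gamma$ and of the $1/(\gamma+b_i)$. Then at least $2^{-n-1}Q-4n\sqrt Q$ elements $\gamma\in\F_Q\setminus\{b_1,\dots,b_n\}$ satisfy these conditions.
\end{lem}

\begin{proof}
Expand the indicator function in characters. Each nontrivial sum belongs to a geometrically irreducible double cover of the line of genus at most $n$. By Weil's bound its absolute value is at most $2n\sqrt Q+n+1$.
\end{proof}

We shall need the case of bounded genus uniformly in the characteristic, so we include a direct proof.

\begin{lem}\label{fixed}
For each $g\ge2$, the pair $(q,g)$ is realizable for all but finitely many $q$.
\end{lem}

\begin{proof}
For $g=2$ there are absolutely simple ordinary jacobians over every finite field \cite[\S1]{HZ}, and these have the required property. Let $g\ge3$. Choose $\bar\mu$ of degree $g$ over $\F_2$ that is not conjugate to $\bar\mu+1$. For odd $g$ the second condition is automatic. For even $g$ the two conditions exclude fewer than $3\cdot2^{g/2}<2^g$ elements of $\F_{2^g}$. Let $A$ be a $g\times g$ matrix over $\F_2$ with eigenvalue $\bar\mu$. We take $B\subset k=F$, with $q$ large, and arrange that $\bar\mu$ is an eigenvalue of $N$ modulo $2$.

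If $q$ is even, choose $B$ so that for each $\alpha\in B$ the numbers $1/(\alpha+\beta)$, $\beta\neq\alpha$, are independent over $\F_2$. This asks for the nonvanishing of a nonzero polynomial of degree bounded in terms of $g$. A choice of nonzero $a_\alpha$ then gives arbitrary values to all symbols $[\alpha,\beta]$ with $\alpha\neq\beta$. By Lemma \ref{redei} we can make $N\equiv A$; the symbols $[0,\alpha]$ adjust the diagonal.

If $q$ is odd, choose the points of $B$ one at a time. By Lemma \ref{weil} we may prescribe one symbol for each of the $g(2g+1)$ unordered pairs. By \eqref{pair} this gives $2^{g(2g+1)}$ different operators $N$ modulo $2$. They all satisfy
$$\omega(Nx,y)+\omega(x,Ny)=\tfrac{q-1}2\,\omega(x,y),$$
and this equation has exactly $2^{g(2g+1)}$ solutions. So every solution occurs, in particular $\mathrm{diag}(A,A^{\mathsf T}+\frac{q-1}2)$ in a symplectic basis.

In both cases $\sigma$ has conjugate eigenvalues $\lambda_i=1+2\mu_i$, where the residues $\bar\mu_i$ are the $g$ conjugates of $\bar\mu$. The only roots of unity congruent to $1$ modulo $2$ are $\pm1$. An equality $\lambda_i=\pm\lambda_j$, or $\lambda_i\lambda_j=\pm q$, gives $\bar\mu_i+\bar\mu_j\in\F_2$ and hence $i=j$. Finally $\lambda_i^2\ne\pm q$, since $\lambda_i$ has degree at least $3$ over $\Q_2$. So Lemma \ref{crit} applies.
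\end{proof}

\section{Polynomials over $\Q_2$}\label{poly}

Consider a decomposition
$$g=td+m,\qquad m=e_1+\dots+e_t,$$
in which $d$ and the $e_j$ are powers of $2$ and $e_j\le d/2$. Put
$$\theta=\frac mt,\quad r=\gcd(g,t),\quad \ell=\frac tr,\quad g'=\frac gr,\quad L=1+\log_2d,\quad\eta=\frac1{4L},$$
and $y_j=e_1+\dots+e_j-j\theta$, so that $y_0=y_t=0$. We call the decomposition \emph{admissible} if
\begin{equation}\label{adm}
d\ge3\theta,\qquad \ell>16L,\qquad 0\le y_j\le\theta-\tfrac12\quad(0\le j\le t).
\end{equation}
Fix an admissible decomposition. Note that $\theta\ge1$, $d\ge4$ and $\eta>4/\ell$.

Normalize the valuation $v$ of $\overline{\Q}_2$ by
$$v(2)=w:=\frac{d+\theta}2=\frac g{2t}=\frac{g'}{2\ell}>2 .$$
Extend it to $\Z_2[[T]]$ and its fraction field by $v(\sum a_iT^i)=\min_i(v(a_i)+i)$.

Choose $h\in\Z[x]$ of degree $r$, with coefficients $0$ and $1$, irreducible modulo $2$, and with $h(0)=1$. Choose integers $0<j_0<\ell$ and $0<i_0<g'$ with $j_0g'-i_0\ell=1$. Put
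$$Z=4^\ell T^{-g'},\qquad W=4^{j_0}T^{-i_0},\qquad G(T)=T^g\,(h(Z)+W).$$
Then $v(Z)=0$ and $v(W)=1/\ell$. The polynomial $G\in\Z[T]$ is monic of degree $g$, with constant term $4^t$. It has the form
\begin{equation}\label{G}
G=T^g+\sum_{j=1}^t4^jG_j,
\end{equation}
where each $G_j$ is $0$ or a power of $T$ with exponent at least $g-2wj$.

\begin{thm}\label{close}
Let $C$ be as in \S\ref{four}, and let $P(T)$ be the characteristic polynomial of $\sigma-1$ on $\Lambda$. If $v(P-G^\nu)\ge\nu g+\eta$, then $\End^0(J)$ is a field of degree $2g$.
\end{thm}

\begin{proof}
Let $2^a$ be the largest power of $2$ dividing $g'$. We use the next lemma, whose proof closes this section.

\begin{lem}\label{roots}
The polynomial $G$ is irreducible over $\Q_2$. If $\tau$ is a root of $G$, then exactly $2^a-1$ of the other roots $\tau'$ satisfy $v(\tau'-\tau)>1$, and for them
$$v(\tau'-\tau)=1+\frac1{\ell(2^a-1)} .$$
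For the remaining ones $v(\tau'-\tau)=1$.
\end{lem}

By the lemma, the $g$ discs $\{x: v(x-\tau)>1+1/\ell\}$ around the roots of $G$ are disjoint. Since $P$ is monic of degree $\nu g$ and $v(P)=v(P(0))=\nu g$, every root $x$ of $P$ has $v(x)=1$. Hence $v(G(x))\ge g+\eta/\nu$. Let $\tau$ be a root of $G$ nearest to $x$. Then $v(x-\tau')\le v(\tau-\tau')$ for the other roots $\tau'$, and so
$$v(x-\tau)\ge g+\frac\eta\nu-\Bigl(g-1+\frac1\ell\Bigr)>1+\frac1\ell .$$
Thus each root of $P$ lies in one of the discs. The Galois group of $\Q_2$ permutes the discs transitively. So each contains exactly $\nu$ roots of $P$, counted with multiplicity, and we can choose conjugate eigenvalues $\lambda_1,\dots,\lambda_g$ of $\sigma$ with one $\lambda_i-1$ in each disc. If $q$ is odd and $x=\lambda_i-1$, then
$$v(\lambda_i-q/\lambda_i)=v(x^2+2x+1-q)=2,$$
so the second root in that disc is $q/\lambda_i-1$.

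Let $\zeta$ be the ratio of two entries of the list in Lemma \ref{crit}. We have shown that $v(\zeta-1)$ is $1$, or $2$, or (if $a\geq1$) $1+1/(\ell(2^a-1))$. Suppose that $\zeta$ is a root of unity. Its order $n>1$ is then a power of $2$, and $v(\zeta-1)=2w/n=(d+\theta)/n$. As $0<\theta<d$, this forces $n=d$, $a\ge1$ and $\ell\theta(2^a-1)=d$. But $\ell\theta=g'-\ell d$ is an integer. Hence $a=1$ and $g'=(\ell+1)d$. This makes $g'$ divisible by $4$, contrary to $a=1$. So Lemma \ref{crit} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{roots}]
Since $v(G)=v(G(0))=g$, all roots of $G$ have valuation $1$. Evaluate $Z$ and $W$ at $\tau$. Then $h(Z)=-W$ has valuation $1/\ell>0$, so the residue degree of $\Q_2(\tau)$ is divisible by $r$.

The value group of $\Q_2(\tau)$ contains $1/(2\ell)$. For odd $g'$ this holds because it contains $1/\ell$ and $g'/(2\ell)$. For even $g'$ put $Y=2^\ell\tau^{-g'/2}$; then $h(Y)^2\equiv h(Z)\pmod 2$, so $v(h(Y))=1/(2\ell)$. Thus the ramification index is divisible by $g'$. As $rg'=g$, the polynomial $G$ is irreducible.

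The roots $\tau(1+x)$ of $G$ with $v(x)>0$ correspond to the zeros of the power series
$$h\bigl(Z(1+x)^{-g'}\bigr)+W(1+x)^{-i_0},$$
which has integral coefficients and no constant term. Modulo $2$ the first summand is a series in $x^{2^a}$. Its coefficient of $x^{2^a}$ is a unit, because $h$ is separable modulo $2$. If $a=0$, the only zero is therefore $x=0$. If $a\ge1$, then $i_0$ is odd. So in the sum the coefficient of $x$ has valuation $1/\ell$, those of $x^i$ with $1<i<2^a$ have valuation at least $1/\ell$, and that of $x^{2^a}$ is a unit. The Newton polygon gives the assertion.
\end{proof}

\section{Choice of the branch points}\label{curves}

Let $\iota(x)=1-x$. An \emph{orbit} will mean an orbit of $\sigma$ in $k_a$. Given an admissible decomposition, we say that $k$ has \emph{enough short orbits} if one can choose $\nu$ orbits of length $e_j$ for each $j$ so that these $\nu t$ orbits, the orbit $\{0\}$, and their images under $\iota$ are $2\nu t+2$ distinct orbits.

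\begin{thm}\label{build}
Let $g$ exceed a suitable absolute constant. Suppose that $g$ has an admissible decomposition with $t\ge g^{1/3}$ and $10m\le d\log_2q$, and that $k$ has enough short orbits. Then $(q,g)$ is realizable.
\end{thm}

The set $S$ will consist of the $\nu t$ \emph{short} orbits just described and of $\nu t$ \emph{long} orbits of length $d$. There are far too many symbols between long orbits to be prescribed by Lemma \ref{weil}. We avoid this difficulty by taking the long orbits to be $\iota$-stable, which makes all these symbols equal. Only the symbols between long and short orbits are prescribed. Those between short orbits will not matter.

\begin{proof}
Take $F=\F_{q^d}$ and put $u=1+T$. For each orbit $i$ in $S$, of length $n_i$, choose a point $\alpha_i$ in it and a lift $\tilde\eps_i\in\Lambda$ of $\eps_{\alpha_i}$. The elements $\sigma^s\tilde\eps_i$ with $0\le s<n_i$ form a basis of $\Lambda$. So
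$$(\sigma^{n_i}-1)\tilde\eps_i=2\sum_jR_{ij}(\sigma)\tilde\eps_j$$
with $R_{ij}\in\Z_2[u]$ of degree less than $n_j$. These relations present $\Lambda$ over $\Z_2[u]$, and therefore
$$P(T)=\det(D-2R),\qquad D=\mathrm{diag}(u^{n_i}-1).$$
Let a bar denote the automorphism $u\mapsto u^{-1}$ of $\Z_2[[T]]$. The following lemma is proved at the end of the section.

\begin{lem}\label{prescribe}
Let $X$ be a matrix over $\Z_2[[T]]$ with $\nu t$ rows and with columns indexed by the short orbits. If $q$ is even, let $Y$ be any matrix of the transposed shape and put $z_i=0$. If $q$ is odd, put $Y=\overline X^{\,\mathsf T}$ and $z_i=\sum_jX_{ij}|_{T=0}$. Then the long orbits, indexed by the rows of $X$, and (for even $q$) the $a_\beta$ can be chosen so that
\begin{itemize}
\item[(i)] $R_{ij}\in(2,T^{d-1})$ if $i$ and $j$ are long;
\item[(ii)] $R_{ij}\equiv X_{ij}+z_iT^{n_j-1}$ and $R_{ji}\equiv Y_{ji}$ modulo $(2,T^{n_j})$ if $i$ is long and $j$ is short.
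\end{itemize}
\end{lem}

For any matrices $A_1,A_2$ over $\Z_2[[T]]$ we have
$$(1-2A_1)(D-2R)(1-2A_2)\equiv D-2(R+A_1D+DA_2)\pmod4 .$$
Also $u^{n_j}-1\equiv T^{n_j}\pmod 2$. So, up to a factor congruent to $1$ modulo $2$, we have $P=\det M$ with $M\equiv D-2R'\pmod 4$, where $R'$ satisfies (i) and satisfies (ii) with equalities. By Theorem \ref{close} it suffices to choose $X$ and $Y$ so that
\begin{equation}\label{goal}
v(\det M-G^\nu)\ge\nu g+\eta .
\end{equation}

\emph{A matrix with determinant $G$.} Take indices $\bb_1,\dots,\bb_t$ of length $d$ and $\bs_1,\dots,\bs_t$ of lengths $e_1,\dots,e_t$; we call them long and short, and again write $n_i$ for the length of $i$. Note that $2wj+y_j=jd+e_1+\dots+e_j$. By \eqref{G} and \eqref{adm},
$$c_j=-G_j\,T^{2wj+y_j-g}$$
is a polynomial with $v(c_j)\ge y_j$. Define a matrix $K$ by
$$K(\bb_j,\bs_j)=1,\qquad K(\bs_j,\bb_{j+1})=1\ \ (j<t),\qquad K(\bs_j,\bb_1)=c_j,$$
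all other entries being $0$. Put $H=\mathrm{diag}(T^{n_i})-2K$. The cycles in the directed graph of $K$ are $\bb_1\to\bs_1\to\dots\to\bb_j\to\bs_j\to\bb_1$, and any two of them meet. Hence
$$\det H=T^g\Bigl(1-\sum_{j=1}^t4^jc_jT^{-2wj-y_j}\Bigr)=G .$$

\emph{Weights.} For $c\in[\frac\theta2-\frac38,\frac\theta2-\frac18]$ define row weights $\rho$ and column weights $\kappa$ by
\begin{align*}
\rho(\bb_j)&=\tfrac d2+y_{j-1}-c,&\kappa(\bb_j)&=\tfrac d2-y_{j-1}+c,\\
\rho(\bs_j)&=\tfrac\theta2+y_j-c,&\kappa(\bs_j)&=\tfrac\theta2-y_{j-1}+c .
\end{align*}
Then $\rho(i)+\kappa(i)=n_i$, so the sum of all the weights is $g$. At the positions $(\bb_j,\bs_j)$, $(\bs_j,\bb_{j+1})$ and $(\bs_j,\bb_1)$ the row and column weights add up to $w$, $w$ and $w+y_j$. Thus $v(H_{ij})\ge\rho(i)+\kappa(j)$ everywhere.

Call an element \emph{negligible} at a position if its valuation exceeds the sum of the row and column weights there by at least $\eta$. Expanding the determinant shows that negligible changes in the entries of $H$ change $\det H$ by an element of valuation at least $g+\eta$.

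By \eqref{adm} we have $|y_j-c|\le\frac\theta2-\frac18$ and $2\theta\le w$. So all weights are at most $w-\frac18$, and the weights of short indices are at most $\frac w2-\frac18$. Since $\eta\le\frac14$, the following are negligible:
\begin{itemize}
\item[(a)] elements of valuation at least $2w$, such as multiples of $4$ or of $2T^{d-1}$, at every position;
\item[(b)] multiples of $2$, if the row and the column are both short;
\item[(c)] $u^n-1-T^n$, for a power of two $n\le d$, if the two weights add up to $n$.
\end{itemize}
For (c), note that $u^n-1-T^n\equiv2T^{n/2}\pmod4$ when $n\geq 2$, so its valuation is at least $n+\theta/2$.

\emph{Even $q$.} Identify the orbits with the indices $\bb_j,\bs_j$, and let $X$ and $Y$ be the corresponding blocks of $K$. By (a)--(c) all entries of $M-H$ are negligible. This gives \eqref{goal}.

\emph{Odd $q$.} Now there are two orbits for each index. For each length $n$ that occurs, choose one index $i(n)$ of that length. There are at most $L$ lengths. Each difference $\rho(i)-\kappa(i)$ is a constant minus $2c$, and $2c$ ranges over a closed interval of length $\frac12=2\eta L$. So we can fix $c$ with
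$$|\rho(i(n))-\kappa(i(n))|\ge\eta\quad\text{for all }n .$$
Introduce labels $i^+$ and $i^-$, with weights $\wt(i^+)=\rho(i)$ and $\wt(i^-)=\kappa(i)$ for both rows and columns. Let $p_n$ be the lighter and $p_n'$ the heavier of the two labels $i(n)^\pm$. Then
\begin{equation}\label{light}
\wt(p_n)\le(n-\eta)/2,\qquad\wt(p'_n)\ge(n+\eta)/2 .
\end{equation}

Let $V_n$ be the free $\Z_2$-module on the orbits of length $n$, with its standard dot product. Over $\F_2$, nondegenerate symmetric bilinear forms that are not alternating are classified by their rank \cite{Albert}. So $V_n$ has a basis, labelled by the $i^\pm$ with $n_i=n$, in which the products $i^+\cdot i^-$ and $p_n\cdot p_n$ are odd and all other products are even. The all-ones vector $\mathbf 1_n$ of $V_n$ satisfies $\mathbf 1_n\cdot x\equiv x\cdot x\pmod2$. Hence $\mathbf 1_n\equiv p_n'\pmod2$.

Regard matrices indexed by orbits as bilinear forms, and write them in the new basis. This multiplies $\det M$ by a unit of $\Z_2$, which does not affect \eqref{goal}. For long $\bb$ and short $\bs$ define
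$$X(\bb^+,\bs^-)=K(\bb,\bs),\quad X(\bb^-,\bs^+)=K(\bs,\bb),\quad X(\bb^+,\bs^+)=X(\bb^-,\bs^-)=0 .$$
List the labels $i^+$ first, and compare $M$ with
$$H_2=\begin{pmatrix}0&H\\H^{\mathsf T}&0\end{pmatrix}.$$
We have $\det H_2=G^2$. Each entry of $H_2$ has valuation at least the sum of its two weights, and the row and column weights total $2g$. So \eqref{goal} will follow if all entries of $M-H_2$ are negligible. Apart from terms of types (a)--(c), there are three contributions.

First, $D$ contributes $u^n-1$ at $(p_n,p_n)$. Its valuation is $n\ge2\wt(p_n)+\eta$.

Second, $Y$ is the transpose of $\overline X$ rather than of $X$. This is harmless, because $v(\bar x-x)\ge v(x)+1$ for all $x\in\Z_2[[T]]$.

Third, for a long basis vector $x$ and a short basis vector $y\in V_n$, the terms $z_iT^{n_j-1}$ contribute
$$-2\,(\mathbf 1_n\cdot y)\,T^{n-1}\sum_{n'<d}X(x,\mathbf 1_{n'})|_{T=0}.$$
This is divisible by $4$ unless $y=p_n$ and some $X(x,p'_{n'})$ has odd constant term. In that case the entry of $H_2$ at $(x,p'_{n'})$ has valuation $w$, so $w\ge\wt(x)+\wt(p'_{n'})$. By \eqref{light},
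$$w+n-1\ge\wt(x)+\frac{1+\eta}2+n-1\ge\wt(x)+\frac{n+\eta}2\ge\wt(x)+\wt(p_n)+\eta .$$
So this contribution is negligible too, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{prescribe}]
Suppose that at least one of the orbits $i,j$ is long, and put $n=\min(n_i,n_j)$. We have
$$N\tilde\eps_i=(1+\sigma^{n_i}+\dots+\sigma^{d-n_i})\sum_{j'}R_{ij'}(\sigma)\tilde\eps_{j'}.$$
Comparing coefficients with Lemma \ref{redei} gives
\begin{equation}\label{Rij}
R_{ij}\equiv\sum_{s=0}^{n-1}[\alpha_i,\sigma^s\alpha_j]\,u^s+[\alpha_i,0]\,T^{n-1}\pmod{(2,T^n)},
\end{equation}
since $1+u+\dots+u^{n-1}\equiv T^{n-1}\pmod2$.

Put $Q=q^{d/2}\ge2^{5m}$ and $E=\F_Q\subset F$. Let $B_0\subset E$ be the union of $\{0\}$ and the short orbits; it has $\nu m+1$ elements. By the choice of these orbits, the numbers $b(\beta)=\beta-\beta^2$ with $\beta\in B_0$ are distinct, and for odd $q$ they differ from $1/4$. For even $q$ put $a_\beta=1$ on $B_0$.

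Each $\alpha_i$ with $i$ long will be a root $\alpha$ of an irreducible polynomial $x^2-x+\gamma\in E[x]$. Irreducibility means that $1-4\gamma$ is a nonsquare in $E$ if $q$ is odd, and that $\Tr_{E/\F_2}\gamma=1$ if $q$ is even. Since $d$ is a power of $2$, the orbit of $\alpha$ has length $d$. For even $q$ we take $a_\alpha\in E^*$ and extend to the orbit by conjugation.

We claim that the orbits can be chosen one after another with arbitrary values of the symbols $[\beta,\alpha]$ for $\beta\in B_0$ and, if $q$ is even, also of the symbols $[\alpha,\beta]$. For odd $q$, the element $\alpha-\beta$ is a square in $F$ exactly when its norm $\gamma-b(\beta)$ is a square in $E$, and $[\alpha,\beta]=[\beta,\alpha]$. For even $q$,
$$[\beta,\alpha]=\Tr_{E/\F_2}\frac1{\gamma+b(\beta)},\qquad[\alpha,\beta]=\Tr_{E/\F_2}\frac{a_\alpha}{\gamma+b(\beta)} .$$
By Lemma \ref{weil}, the number of $\gamma$ giving an irreducible polynomial and the required $[\beta,\alpha]$ is at least
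$$2^{-2m-3}Q-(8m+8)\sqrt Q\ge2^{2m},$$
as $m\ge t\ge g^{1/3}$ is large. We discard at most $2g$ values that belong to orbits already chosen. For even $q$ we also discard the at most $m2^{m+1}$ values for which the numbers $1/(\gamma+b(\beta))$ are dependent over $\F_2$. Some $\gamma$ remains. For even $q$, there are then $Q/2^{m+1}>1$ elements $a_\alpha$ giving the required $[\alpha,\beta]$, and we pick a nonzero one. This proves the claim.

For $i$ long, $j$ short and $0\le s<n_j$, let $[\alpha_i,\sigma^s\alpha_j]$ and $[\sigma^{-s}\alpha_j,\alpha_i]$ be the coefficients of $u^s$ in the images of $X_{ij}$ and $Y_{ji}$ in $\F_2[u]/(u^{n_j}-1)$. For odd $q$ these two prescriptions agree. Choose $[0,\alpha_i]$ so that
\begin{equation}\label{sumzero}
\sum_{\beta\in B_0}[\beta,\alpha_i]=0 .
\end{equation}
For even $q$ require also $[\alpha_i,0]=0$. In both cases $[\alpha_i,0]\equiv z_i\pmod2$. Elements of $E$ are squares in $F$ when $q$ is odd, and have absolute trace $0$ in $F$ when $q$ is even. So $[\alpha_j,0]=0$ for short $j$, and \eqref{Rij} gives (ii).

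All points of the long orbits have trace $1$ over $E$. So the difference of two of them has trace $0$. If $q$ is odd, any two nonzero elements of trace $0$ differ by a factor in $E^*$, which is a square in $F$. If $q$ is even, such elements lie in $E$. In both cases $[\alpha,\alpha']$ has one and the same value for all pairs of distinct points of the long orbits. The number of these points is even, so by \eqref{sumzero} the symbols $[\alpha,\alpha]$ have this value as well. Now \eqref{Rij} gives (i).
\end{proof}

\section{Sums of powers of two}\label{sums}

In this section $g$ exceeds a suitable absolute constant, and all implied constants are absolute. We write $\|x\|$ for the distance from $x$ to the nearest integer. We consider triples $(d,e,t)$ of positive integers in which $d$ and $e$ are powers of $2$ and
\begin{equation}\label{sizes}
g^{1/2}\le d\le g^{3/5},\qquad g^{1/400}\le e\le g^{1/10},\qquad \xi:=\frac{g-td}{te}\in\Bigl[\frac{17}{16},\frac32\Bigr].
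\end{equation}
Call such a triple \emph{good} if there are integers $a$ and $n\ge1$ with
\begin{equation}\label{good}
\frac1t\le\xi-\frac an\le\frac1{ne^2}.
\end{equation}

\begin{lem}\label{walk}
If $r_q$ divides $g$ and there is a good triple with $10(g-td)\le d\log_2q$, then $(q,g)$ is realizable.
\end{lem}

\begin{proof}
Put $m=g-td$, $\theta=m/t=\xi e$ and $\delta=n\theta-ae$. Then $ne/t\le\delta\le1/e$. The denominator of $\theta$ is $\ell$, so $\ell\ge1/\delta\ge e>16L$. Also $d\ge3\theta$, $2e\le d/2$ and $t\ge g^{1/3}$.

Write the least nonnegative residue of $g$ modulo $e$ as a sum $f_1+\dots+f_p$ of distinct powers of $2$, possibly empty. Put
$$S_i=f_1+\dots+f_{i-1},\qquad j_i=n\lceil S_i/\delta\rceil\qquad(1\le i\le p).$$
Since $1/\delta\ge3$, consecutive $j_i$ differ by at least $2$, and $j_i\le n((e-1)/\delta+1)\le t-2$.

Starting from $x_0=0$, define $e_{j+1}$ and $x_{j+1}=x_j+\theta-e_{j+1}$ as follows. If $j=j_i$ for some $i$, take $e_{j+1}=f_i$. Otherwise take $e_{j+1}\in\{e,2e\}$ so that $x_{j+1}\in[0,e)$.

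We check by induction that this is possible and that $0\le x_j\le\theta-\frac12$. For a step of the second kind, the inequalities for $x_j$ give $e\le x_j+\theta<3e$, and $x_{j+1}<e\le\theta-\frac12$. If $j=j_i$, then either $j=0$ or the preceding step was of the second kind, so $x_j\in[0,e)$. Moreover,
$$x_j\equiv j_i\theta-S_i\equiv\delta\lceil S_i/\delta\rceil-S_i\pmod e .$$
Hence $0\le x_j<\delta$, and $x_{j+1}=x_j+\theta-f_i$ lies in $[0,\theta-\frac12]$.

The last step is of the second kind and $x_t\equiv m-\sum f_i\equiv0\pmod e$. So $x_t=0$, that is, $\sum e_j=m$. Rotate the sequence $(e_j)$ cyclically so that it starts just after an index where $x_j$ is largest. Then $0\le y_j\le\theta-\frac12$, and the decomposition is admissible.

It remains to find the short orbits. Let $s\ge2$ be a power of $2$. A point $\beta$ of an $\iota$-stable orbit of length $s$ satisfies $\sigma^{s/2}\beta=1-\beta$. So there are at least $(q^s-2q^{s/2})/(2s)$ pairs $\{O,\iota O\}$ of distinct orbits of length $s$. This exceeds $2t$ for $s=e$ and $s=2e$. It is at least $\nu$ if $s\ge4$, and also if $s=2$ and $q\ge4$. In length $1$ there are $\lfloor q/2\rfloor-1$ such pairs besides $\{\{0\},\{1\}\}$, and this is at least $\nu$ unless $q\in\{2,3,5\}$. Each length below $e$ occurs at most once among the $e_j$ and is divisible by $r_q$. So $k$ has enough short orbits, and Theorem \ref{build} applies.
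\end{proof}

\begin{lem}\label{bad}
If a triple satisfying \eqref{sizes} is not good, then $\|n_0\xi\|<4e^4/t$ for some positive integer $n_0\le2e^2$.
\end{lem}

\begin{proof}
By Dirichlet's theorem there is $n_0\le2e^2$ with $\epsilon=\|n_0\xi\|<1/(2e^2)$. Suppose that $\epsilon\ge4e^4/t$. The multiples of $n_0\xi$ move around $\mathbb R/\Z$ in steps of length $\epsilon$. So for some $n=jn_0$ with $1\le j\le1/\epsilon$ the fractional part of $n\xi$ lies in $[1/(2e^2),1/e^2]$. Since $n\le2e^2/\epsilon\le t/(2e^2)$, we obtain \eqref{good}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Part (ii) follows from (i) and Lemma \ref{fixed}. By Lemma \ref{walk}, to prove (i) it suffices to find, for each large $g$, a good triple with $g-td\le19d$.

Choose a power of two $d$ with $g^{201/400}\le d<2g^{201/400}$. Let $e$ be the power of two for which $\mu=ge/d^2$ lies in $[8,16)$. Then $e$ has order of magnitude $g^{1/200}$. For $s=1$ and $s=e^7$ put $d_s=sd$ and $e_s=s^2e$, so that $ge_s/d_s^2=\mu$. There are two consecutive integers $t$ for which $z=g/d_s-t$ lies in $[\mu+1,\mu+3)$. For the triple $(d_s,e_s,t)$ we have $g-td_s=zd_s<19d_s$ and
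\begin{equation}\label{xi}
\xi=\frac z\mu\Bigl(1+\frac zt\Bigr)=\frac{d_s}{e_s}-\frac t\mu+\frac{z^2}{\mu t}.
\end{equation}
Here $d_s/e_s$ is an integer and $8<z^2/\mu<46$. All four triples satisfy \eqref{sizes}. We show that one of them is good.

Let $t$ and $t-1$ be the two values for $s=1$, and suppose that neither triple is good. By Lemma \ref{bad} and \eqref{xi}, there are $n_1,n_2\le2e^2$ such that $\|n_1t/\mu\|$ and $\|n_2(t-1)/\mu\|$ are $O(e^4/t)$. With $n_0=n_1n_2\le4e^4$ we get
$$\|n_0t/\mu\|=O(e^6/t),\qquad\|n_0/\mu\|=O(e^6/t).$$
Now take $s=e^7$, let $t'$ be one of the two corresponding integers, and let $\xi'$ be its value of $\xi$. The integer $st'-t$ is $O(s)$. Hence $\|n_0st'/\mu\|=O(se^6/t)$. So $t'/\mu$ differs from a fraction with denominator $n=n_0s$ by $O(e^6/t)=O(1/(et'))$. By \eqref{xi} there is an integer $a$ with
$$\frac1{t'}\le\xi'-\frac an\le\frac{50}{t'} .$$
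Finally, $ne_s^2\le4e^{41}$, while $t'\ge e^{90}$. So $50/t'\le1/(ne_s^2)$, and $(d_s,e_s,t')$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
It suffices to count the exceptional $g$ in $[X,2X)$ for large $X$. Let $d$ run over the powers of $2$ in $[X^{0.505},X^{0.51}]$. Given $g$ and $d$, let $e$ be the power of $2$ for which $\mu=ge/d^2$ lies in $[\frac1{32},\frac1{16})$. The number $\mu$ does not depend on $d$, and $X^{0.01}/64\le e\le X^{0.02}$. Put $t=\lfloor g/d\rfloor$ and $z=g/d-t$. If
\begin{equation}\label{window}
9\mu/8\le z\le11\mu/8,
\end{equation}
then \eqref{sizes} holds, by the first formula in \eqref{xi}, and $10(g-td)\le d$. So, by Lemma \ref{walk}, a multiple $g$ of $r_q$ can be exceptional in only two ways: either \eqref{window} fails for all $d$, or it holds for some $d$ whose triple is not good.

The interval in \eqref{window} has length at least $2^{-7}$, so it contains an interval $[i/256,(i+1)/256)$ with $i$ an integer. The number $z$ lies in the latter exactly when the eight binary digits of $g$ just below the place of $d$ form the pattern $i$. As $d$ varies, we get at least a constant times $\log X$ disjoint blocks of eight digits. Hence, for some $c>0$, all but $O(X^{1-c})$ integers $g$ show each of the $256$ patterns in some block. This bounds the exceptions of the first kind.

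For the second kind, there are $O(X^{1/2})$ possible triples $(d,e,t)$. Fix one. As $g$ varies, $\xi\in[1,2]$ runs through multiples of $1/(te)$. For a given $n_0\le2e^2$, the inequality $\|n_0\xi\|<4e^4/t$ holds for $O(e^5)$ of them. By Lemma \ref{bad}, the triple fails to be good for $O(e^7)=O(X^{0.14})$ values of $g$. So there are $O(X^{0.64})$ exceptions of the second kind.
\end{proof}

\end{document}
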